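\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{THM}{Theorem}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\vol}{vol}
\def\C{\mathbb C}
\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\F{\mathcal F}
\def\E{\mathcal E}
\def\KF{{K_{\F}}}
\def\db{\bar\partial}
\def\ddb{i\partial\bar\partial}

\begin{document}

\title[One-forms along regular foliations]
{Zeros of one-forms along regular foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Foliation, Holomorphic One-Form, Numerical Dimension}

\begin{abstract}
We extend the theorem of Popa and Schnell on zeros of holomorphic one-forms to
regular foliations of any dimension and codimension on projective manifolds,
and from trivial to nef quotients of the tangent bundle.
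\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\F$ be a regular holomorphic foliation on a complex projective manifold $X$,
with tangent bundle $T\F$ and canonical bundle $\KF=\det T^*\F$. One says that $\F$
is of general type if $\KF$ is big.

On a manifold of general type every holomorphic $1$-form has a zero. It is natural
to ask for the same statement along a foliation: if $\F$ is of general type, must
every holomorphic $1$-form vanish on $T_x\F$ for some $x\in X$? The leaves are in
general not compact, and $\F$ is not assumed to have a transverse invariant measure,
so the Hodge theory used for manifolds is not available. As far as we know the
question has not been treated, although we do not know a place where it is recorded
as a conjecture. In this paper we answer it affirmatively, and we prove the sharp
bound on the numerical dimension of $\KF$ which underlies it.

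\subsection{Previous results}
The results we know concern the foliation with a single leaf, $T\F=TX$. The problem
goes back to Carrell \cite{Carrell}. The existence of zeros was proved by Zhang
\cite{Zhang} when $K_X$ is ample, by Hacon and Kov\'acs \cite{HK} for minimal
manifolds of general type, and by Luo and Zhang \cite{LZ} for threefolds of general
type. Popa and Schnell \cite{PS} settled the conjectures made in the last two papers,
using Hodge modules. Their theorem says that if $X$ carries $k$ holomorphic $1$-forms
which are linearly independent at every point, then
\[
    \kappa(X)\le \dim X-k .
\]
Villadsen \cite{Villadsen} gave a proof based on classical Hodge theory, and Wei
\cite{Wei} obtained a logarithmic version. The hypothesis means that $TX$ has a
trivial quotient of rank $k$. Nef quotients appear in Kov\'acs's work \cite{Kovacs}
on smooth families over a base with nef tangent bundle.

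\subsection{Main results}
We write $\kappa$ for the Iitaka dimension of a line bundle and $\nu$ for its
numerical dimension, recalled in \S\ref{S:nu}.

\begin{THM}\label{TI:main}
Let $\F$ be a regular foliation on a projective manifold $X$. If $T\F$ surjects onto
a nef vector bundle of rank $k$, then
\[
    \kappa(\KF)\le\nu(\KF)\le \dim X-k .
\]
\end{THM}

Nothing is assumed on $K_X$ or on the dynamics of $\F$, and the bound is attained by
foliations with non-algebraic leaves (Remark \ref{R:sharp}). When $T\F=TX$ and the
quotient is trivial we recover the theorem of Popa and Schnell, which is not used in
the proof. For an arbitrary nef quotient we do not know a reference even when
$T\F=TX$. In that case the theorem says that a regular distribution of codimension $k$
with nef normal bundle forces $\kappa(X)\le\dim X-k$.

\begin{COR}\label{CI:zeros}
Let $\F$ be a regular foliation on a projective manifold $X$.
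\begin{enumerate}
\item If $\F$ is of general type and $N$ is a nef line bundle, then every section of
$T^*\F\otimes N$ has a zero. In particular, every holomorphic $1$-form on $X$
vanishes on $T_x\F$ for some $x$.
\item Let $f:X\to Z$ be a morphism to a projective manifold with nef tangent bundle,
such as an abelian variety or a projective space. If the restriction of $f$ to every
leaf is a submersion, then $\nu(\KF)\le\dim X-\dim Z$.
\end{enumerate}
\end{COR}

Compactness of the leaves is replaced by the following existence result. Norms and
volumes are those induced by smooth metrics on $X$; the choice of these metrics does
not affect the statement. A property holds for almost every leaf if the union of the
leaves where it fails has Lebesgue measure zero.

\begin{THM}\label{TI:forms}
Let $\F$ be a regular foliation on a projective manifold $X$, with $\KF$
pseudo-effective. There exist an ample line bundle $A$ on $X$ and a constant
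$c\in(0,1)$ with the following property. For almost every leaf $L$ and every integer
$m\ge1$, there is a non-zero holomorphic section $s$ of $K_L^{m}\otimes A$ on $L$
such that
\[
    \int_L |s|^{2\lambda/m}\,dV<\infty
    \qquad\text{whenever}\quad 1-\frac{c}{\sqrt m}\le\lambda\le1 .
\]
\end{THM}

We use in an essential way that the leaves are complete. Whether Theorem
\ref{TI:main} extends to foliations with canonical singularities is left open.

\subsection{Outline}
Section \ref{S:prelim} fixes the notation, recalls two $L^2$ vanishing theorems, and
collects some estimates on the leaves. Theorem \ref{TI:forms} is proved in Section
\ref{S:forms}. Starting from a square integrable section, we lower the exponent of
integrability in small steps, using at each step the previous section as a weight.
Such weights appear in the $L^{2/m}$ extension theorem of Berndtsson and P\u aun
\cite{BP}. The gain at each step comes from a form of the Combes--Thomas estimate
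\cite{CT}.

Section \ref{S:koszul} treats quotients of rank one on finite covers of $X$. The
section $s$ defines a singular metric on $K_L$ which loses an amount of order $1/m$
of positivity. By Theorem \ref{TI:forms} it can be mixed with a strictly positive
metric in a proportion of order $1/\sqrt m$ without losing integrability, and for
large $m$ the gain exceeds the loss. We then play a Koszul complex against Nakano's
vanishing theorem, as is done on compact manifolds in \cite{GL,Zhang}. The idea of
mapping an exact complex into a complex of forms on a cover is due to Viehweg and Zuo
\cite{VZ}, see also \cite{PS}. Forms with values in the dual of a pseudo-effective
line bundle are measured with a singular metric as in \cite{DemFrob} and
\cite[Section 5]{LPT}. Section \ref{S:proof} reduces quotients of higher rank to
quotients of rank one and completes the proof of Theorem \ref{TI:main}.


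\section{Preliminaries}\label{S:prelim}

\subsection{Foliations and metrics}
Throughout, $X$ is a connected projective manifold of dimension $n$. A regular
foliation $\F$ of dimension $r\ge1$ is given by an involutive subbundle
$T\F\subset TX$ of rank $r$. Its leaves are connected immersed submanifolds, endowed
with their manifold topology. The restriction of $\KF$ to a leaf $L$ is $K_L$.

The curvature of a metric on a line bundle, locally written $e^{-\varphi}$, is
$\ddb\varphi$. A line bundle with a smooth metric of curvature $\Theta$ is
pseudo-effective if and only if $\Theta+\ddb u\ge0$ for some quasi-plurisubharmonic
function $u$. It is nef if and only if it has smooth metrics of curvature at least
$-\varepsilon\omega$ for every $\varepsilon>0$, where $\omega$ is a fixed K\"ahler
form.

\subsection{Numerical dimension}\label{S:nu}
We use the definition of \cite{BDPP}. Let $D$ be a pseudo-effective divisor and $A$
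an ample divisor on $X$. Then $\nu(D)$ is the largest integer $j$ for which there is
$c_0>0$ with the following property. For every rational $\varepsilon>0$, there are a
birational morphism $\mu:\tilde X\to X$ from a projective manifold and a nef
$\Q$-divisor $D'$ on $\tilde X$ such that $\mu^*(D+\varepsilon A)-D'$ is
$\Q$-linearly equivalent to an effective $\Q$-divisor, and
\[
    D'^{\,j}\cdot(\mu^*A)^{n-j}\ge c_0 .
\]
If $D$ is not pseudo-effective we set $\nu(D)=-\infty$. One has $\kappa(D)\le\nu(D)$,
and $\nu(D)=n$ if and only if $D$ is big.

\subsection{Vanishing theorems}
Let $(M,\omega)$ be a complete K\"ahler manifold of dimension $r$ and let $G$ be a
holomorphic line bundle on $M$. The operator $\db$ is taken in the sense of
distributions. The first statement is Demailly's version of H\"ormander's estimate
\cite[Th\'eor\`eme 5.1]{Dem82}.

\begin{thm}\label{T:hormander}
Suppose that $G$ has a singular Hermitian metric of curvature at least
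$\gamma\omega$, where $\gamma>0$ is a constant. If $q\ge1$ and $f$ is a $\db$-closed
$L^2$ form of type $(r,q)$ with values in $G$, then $f=\db g$ for some $g$ with
$\|g\|\le\gamma^{-1/2}\|f\|$.
\end{thm}

The second is the $L^2$ version of the Akizuki--Nakano theorem. It follows from the
identity $\Delta''=\Delta'+(r-p-q)$, see \cite[Chapter VIII, \S4]{DemBook}.

\begin{thm}\label{T:nakano}
Suppose that $G$ has a smooth Hermitian metric of curvature $-\omega$, and let
$p+q<r$. Then every $\db$-closed $L^2$ form of type $(p,q)$ with values in $G$ is
$\db$ of an $L^2$ form. If $q=0$, it is zero.
\end{thm}

\subsection{Geometry of the leaves}\label{S:leaves}
Fix an ample line bundle $A$ on $X$, with a smooth metric whose curvature $\omega$ is
a K\"ahler form. Let $B(R)\subset\C^r$ be the ball of radius $R$. Fix finitely many
foliated charts $B(2)\times T_\alpha$, each relatively compact in a larger foliated
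chart, such that the sets $B(1)\times T_\alpha$ cover $X$. A leaf meets each chart in
a countable disjoint union of plaques $B(2)\times\{t\}$.

Since $X$ is compact, the leaves are complete for $\omega$ and their curvature is
uniformly bounded. By the Bishop--Gromov inequality there is $C_0>0$ such that, on
every leaf $L$,
\begin{equation}\label{E:growth}
    \int_L e^{-C_0\rho}\,dV<\infty .
\end{equation}
Here $\rho$ is the distance in $L$ to a base point. It is Lipschitz, and
$|\db\rho|\le1$.

Let $\pi:Y\to X$ be a finite surjective morphism from a projective manifold. By
Sard's theorem, the critical values of the maps
$\pi^{-1}(B(2)\times T_\alpha)\to T_\alpha$ have measure zero. Their saturation is a
countable union of images under holonomy maps, so it has measure zero as well. Hence
$\pi$ is transverse to almost every leaf. For such a leaf $L$, the fiber product
$L\times_XY$ is an $r$-dimensional manifold immersed in $Y$. It is proper over $L$
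with finite fibers. Therefore each of its connected components maps onto $L$, and is
complete for any K\"ahler metric of $Y$.

\begin{lemma}\label{L:cover}
Let $L$ be a leaf transverse to $\pi$ and let $M$ be a component of $L\times_XY$. Let
$s$ be a holomorphic section on $L$ of a Hermitian line bundle defined on $X$. If
$\int_L|s|^p\,dV<\infty$ for some $p>0$, then $|s|$ is bounded and
$\int_M|\pi^*s|^p\,\omega_Y^r<\infty$ for every K\"ahler form $\omega_Y$ on $Y$.
\end{lemma}
\begin{proof}
By the submean value inequality, the supremum of $|s|^p$ on $B(1)\times\{t\}$ is at
most a uniform constant times its integral on $B(2)\times\{t\}$. So the sum of these
suprema over all the plaques of $L$ is finite. It remains to bound uniformly the
volume of the preimage in $M$ of $B(1)\times\{t\}$.

As $\pi^*A$ is ample and all K\"ahler forms on $Y$ are comparable, we may assume that
$\omega_Y=\pi^*\omega+\ddb f$ with $f$ smooth. Choose balls
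$B(1)=B_r\Subset\dots\Subset B_0=B(2)$, and non-negative cut-off functions $\chi_j$
with compact support in $B_{j-1}$ and equal to $1$ on $B_j$. Let $V_j$ be the
integral of $\omega_Y^j\wedge\pi^*\omega^{r-j}$ over the preimage of
$B_j\times\{t\}$. Since $M\to L$ is proper, Stokes' formula gives
\[
    V_j\le\int\big(\pi^*(\chi_j\omega)+f\,\pi^*\ddb\chi_j\big)\wedge
    \omega_Y^{j-1}\wedge\pi^*\omega^{r-j}\le C\,V_{j-1},
\]
with $C$ independent of the plaque. Finally, $V_0$ is at most $\deg\pi$ times the
integral of $\omega^r$ on the plaque, which is uniformly bounded.
\end{proof}


\section{Integrable pluricanonical forms}\label{S:forms}

The purpose of this section is to prove Theorem \ref{TI:forms}.

\subsection{Exponential decay}
The square root in the next lemma is the source of the $\sqrt m$ in Theorem
\ref{TI:forms}.

\begin{lemma}\label{L:decay}
Let $L$ be a leaf, and let $G$ be a line bundle on $L$ with a singular Hermitian
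metric of curvature at least $\gamma\omega$, $\gamma>0$. If $K_L\otimes G$ has a
non-zero $L^2$ holomorphic section $s$, then it has a non-zero holomorphic section
$s'$ such that
\[
    \int_L|s'|^2\,e^{\sqrt\gamma\,\rho}\,dV<\infty ,
\]
the norm being that of the singular metric.
\end{lemma}
\begin{proof}
Let $\mathcal H^q$ be the Hilbert space of $L^2$ forms of type $(r,q)$ with values in
$G$. Convergence in $\mathcal H^q$ implies convergence in $L^2_{\rm loc}$ for a
smooth metric, so the $\db$-closed forms constitute a closed subspace. For $q\ge1$
define $h:\mathcal H^q\to\mathcal H^{q-1}$ by projecting orthogonally onto this
subspace and taking the $\db$-primitive of minimal norm. By Theorem
\ref{T:hormander}, $h$ is a linear operator of norm at most $\gamma^{-1/2}$. If
$g\in\mathcal H^1$ and $\db g\in\mathcal H^2$, then
\begin{equation}\label{E:homotopy}
    g=\db hg+h\db g .
\end{equation}

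Put $\delta=\sqrt\gamma/2$ and $a=\delta\,\db\rho$. The operator
$g\mapsto h(a\wedge g)$ has norm at most $1/2$ on $\mathcal H^0$ and on
$\mathcal H^1$. Hence there is $f\in\mathcal H^0$ such that
\[
    f=s+h(a\wedge f),
\]
and $f\ne0$ because $s\neq0$. Notice that $\db f=\db h(a\wedge f)$ belongs to
$\mathcal H^1$. Since $\rho$ is Lipschitz, $\db(a\wedge f)=-a\wedge\db f$. Applying
\eqref{E:homotopy} to $a\wedge f$ we get
\[
    a\wedge f=\db f-h(a\wedge\db f).
\]
As $a\wedge a=0$, the form $g=\db f-a\wedge f$ satisfies $g=h(a\wedge g)$, and
therefore vanishes. This means that $s'=e^{-\delta\rho}f$ is holomorphic. The
integral in the statement is $\|f\|^2$.
\end{proof}

\subsection{Lowering the exponent}\label{S:lower}
Assume that $\KF$ is pseudo-effective. Let $\chi:\C^r\to[0,1]$ be a smooth function
with compact support in $B(1)$, equal to $1$ near the origin. For a point
$x=(z_0,t)$ of $B(1)\times T_\alpha$, the formula
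\[
    \phi_x=r\,\chi(z-z_0)\log|z-z_0|^2
\]
defines a non-positive function on the plaque through $x$, which we extend by zero to
the leaf. After replacing $A$ by a power, once and for all, we may assume that
$\ddb\phi_x\ge-\omega/2$ for every $x$.

Give $\KF$ the metric induced by $\omega$, of curvature $\Theta_K$, and choose a
quasi-plurisubharmonic function $u\le0$ on $X$ with $\Theta_K+\ddb u\ge0$. Almost
every leaf contains a point where $u$ is finite. Fix such a leaf $L$ and an integer
$m\ge1$. For a holomorphic section $s$ of $K_L^m\otimes A$ put
\[
    F_s=|s|^2e^{-mu},
\]
where the norm is the smooth one. We say that a pair $(p,\beta)$, with $p>0$ and
$\beta\ge0$, is \emph{admissible} if there is $s\neq0$ such that
\[
    \int_L F_s^{\,p}\,e^{\beta\rho}\,e^u\,dV<\infty .
\]

\begin{lemma}\label{L:start}
The pair $(1,0)$ is admissible.
\end{lemma}
\begin{proof}
Let $x\in L$ be a point where $u$ is finite. The Lelong number of $u_{|L}$ at $x$ is
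zero, so $e^{-(m-1)u}$ is integrable on a neighborhood of $x$ in $L$, by Skoda's
integrability theorem. Let $f$ be a smooth section of $K_L^m\otimes A$ with compact
support in this neighborhood, which is holomorphic and non-vanishing near $x$.

Multiply the smooth metric of $K_L^{m-1}\otimes A$ by $e^{-(m-1)u-\phi_x}$. The new
metric has curvature at least $\omega/2$, and $\db f$ is square integrable for it. By
Theorem \ref{T:hormander} there is a square integrable $g$ with $\db g=\db f$. Near
$x$ the section $g$ is holomorphic and $e^{-\phi_x}$ is not integrable, so $g(x)=0$.
Thus $s=f-g$ is holomorphic and non-zero, and $F_se^u=|s|^2e^{-(m-1)u}$ is
integrable.
\end{proof}

\begin{lemma}\label{L:improve}
Let $1/m\le p\le1$. If $(p,0)$ is admissible, then so is $(p,\sqrt p/2)$.
\end{lemma}
\begin{proof}
Suppose that $(p,\beta)$ is admissible, with section $s$. Multiply the smooth metric
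of $G=K_L^{m-1}\otimes A$ by $e^{-\psi}$, where
\[
    \psi=(1-p)\log|s|^2+(pm-1)\,u .
\]
Since $\ddb\log|s|^2\ge-m\Theta_K-\omega$, the curvature of the new metric is at
least
\[
    (pm-1)(\Theta_K+\ddb u)+p\,\omega\ \ge\ p\,\omega .
\]
The section $s$ is square integrable for this metric, because
$|s|^2e^{-\psi}=F_s^{\,p}e^u$. Lemma \ref{L:decay} provides $s'\ne0$ such that
\[
    \int_L F_{s'}\,F_s^{\,p-1}\,e^{\sqrt p\,\rho}\,e^u\,dV<\infty .
\]
Put $\beta'=p\sqrt p+(1-p)\beta$. Almost everywhere we have
\[
    F_{s'}^{\,p}\,e^{\beta'\rho}
    =\big(F_{s'}F_s^{\,p-1}e^{\sqrt p\,\rho}\big)^{p}\,
     \big(F_s^{\,p}e^{\beta\rho}\big)^{1-p},
\]
so $(p,\beta')$ is admissible by H\"older's inequality. The iterates of $0$ under
$\beta\mapsto\beta'$ converge to $\sqrt p$, and hence exceed $\sqrt p/2$ after
finitely many steps.
\end{proof}

\subsection{Proof of Theorem \ref{TI:forms}}
We keep the notation of \S\ref{S:lower}. Put $c=1/(2C_0+1)$ and $\beta=1/(2\sqrt m)$,
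and let $1-c/\sqrt m\le\lambda\le1$. Then $\lambda\beta\ge(1-\lambda)C_0$. Thus every
function $F\ge0$ on $L$ satisfies
\begin{equation}\label{E:interp}
    F^\lambda\le\big(F\,e^{\beta\rho}\big)^{\lambda}\,
    \big(e^{-C_0\rho}\big)^{1-\lambda}.
\end{equation}

Suppose that $(p,0)$ is admissible and $1/m\le p\le1$. By Lemma \ref{L:improve},
$(p,\beta)$ is admissible. We apply \eqref{E:interp} to $F=F_s^{\,p}$ and integrate
against $e^u\,dV$. Since $u\le0$, H\"older's inequality and \eqref{E:growth} show
that $(\lambda p,0)$ is admissible. The range of $\lambda$ does not depend on $p$.
Starting from Lemma \ref{L:start}, we therefore reach $(1/m,0)$ after finitely many
steps.

One more application of Lemma \ref{L:improve} shows that $(1/m,\beta)$ is admissible.
For $p=1/m$ the function $u$ cancels, and we have a section $s\ne0$ with
\[
    \int_L|s|^{2/m}\,e^{\beta\rho}\,dV<\infty .
\]
The theorem follows from \eqref{E:interp} with $F=|s|^{2/m}$, H\"older's inequality,
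and \eqref{E:growth}. \qed

\medskip

When $\F$ is of general type the twist by $A$ can be removed. We record this although
it is not needed later.

\begin{cor}
Almost every leaf $L$ of a regular foliation of general type carries, for every large
$\ell$, a non-zero section $s$ of $K_L^\ell$ with $\int_L|s|^{2/\ell}\,dV<\infty$.
\end{cor}
\begin{proof}
Fix $a\ge1$ and a non-zero section of $K_\F^{a}\otimes A^{-1}$ on $X$. Multiply it by
the section of Theorem \ref{TI:forms}, and take $\lambda=m/(m+a)$ with $m$ large.
\end{proof}


\section{The Koszul complex}\label{S:koszul}

In this section we prove the following statement.

\begin{thm}\label{T:line}
Let $\F$ be a regular foliation on $X$ with $\KF$ pseudo-effective, and let
$\pi:Y\to X$ be a finite surjective morphism from a projective manifold. If
$\pi^*T\F$ surjects onto a nef line bundle $N$, then $\pi^*\KF\otimes N$ is not big.
\end{thm}

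We argue by contradiction. Put $K=\pi^*\KF$ and
\[
    G_j=(K\otimes N^j)^{-1},\qquad 0\le j\le r .
\]
By Kodaira's lemma, $K\otimes N$ is $\Q$-linearly equivalent to $H+E$, with $H$ an
ample and $E$ an effective $\Q$-divisor. Let $\omega_Y$ be a K\"ahler form which is
the curvature of a metric on $H$.

Choose a leaf $L$ which satisfies the conclusion of Theorem \ref{TI:forms}, is
transverse to $\pi$, and is not contained in $\pi(\operatorname{Supp}E)$. Let $M$ be
a connected component of $L\times_XY$. It is complete for $\omega_Y$ and it is not
contained in $\operatorname{Supp}E$.

\subsection{An integrable weight}
Let $A$ and $c$ be as in Theorem \ref{TI:forms}, and let $\omega$ be the curvature of
$A$. Fix $m$ so large that, for some $\delta>0$,
\begin{equation}\label{E:gain}
    \frac{c}{\sqrt m}\,\omega_Y-\frac1m\,\pi^*\omega\ \ge\ 2\delta\,\omega_Y .
\end{equation}
Put $\lambda=1-c/\sqrt m$, and let $s$ be the section given by Theorem
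\ref{TI:forms}. Since $N$ is nef, it has a smooth metric whose curvature satisfies
$r\,\Theta_N\ge-\delta\omega_Y$. We still write $\Theta_K$ for the curvature of $K$.
There is a function $v$ on $Y$, which is the sum of a smooth function and of the
logarithms of the squared norms of equations of the components of $E$, weighted by
their coefficients, such that
\[
    \Theta_K+\Theta_N+\ddb v=\omega_Y\qquad\text{outside }\operatorname{Supp}E .
\]
On $M$ we consider the function
\[
    w=\frac{\lambda}{m}\log|\pi^*s|^2+(1-\lambda)\,v-C_1 .
\]
By Lemma \ref{L:cover} we can choose the constant $C_1$ so that $w\le-1$, and we have
\begin{equation}\label{E:mass}
    \int_M e^w\,\omega_Y^r<\infty .
\end{equation}

The function $w$ is quasi-plurisubharmonic. It is smooth on the complement $M^\circ$
of the analytic set $\{\pi^*s=0\}\cup(M\cap\operatorname{Supp}E)$, and tends to
$-\infty$ along this set. On $M^\circ$ the form $\ddb w$ is the restriction of a
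smooth form on $Y$, so it is bounded. For $1\le j\le r$ we have on $M^\circ$
\begin{equation}\label{E:positive}
    \Theta_K+j\Theta_N+\ddb w
    =(j-1+\lambda)\,\Theta_N-\frac{\lambda}{m}\,\pi^*\omega+(1-\lambda)\,\omega_Y
    \ \ge\ \delta\,\omega_Y ,
\end{equation}
by \eqref{E:gain} and the choice of the metric on $N$.

\begin{lemma}\label{L:gradient}
The integral $\int_{M^\circ}e^w\,|dw|^2\,\omega_Y^r$ is finite.
\end{lemma}
\begin{proof}
Norms and integrals are taken with respect to $\omega_Y$. Locally on $M$ we can write
$w=w_1+w_2$, with $w_1$ plurisubharmonic and $w_2$ smooth. The current $\ddb e^{w_1}$
is positive, hence of locally finite mass, and on $M^\circ$ it dominates
$e^{w_1}i\partial w_1\wedge\db w_1$. So $e^w|dw|^2$ is locally integrable on $M$.

If $\chi$ is a Lipschitz function with compact support in $M^\circ$, then
\[
    \int\chi^2e^w|dw|^2=-2\int\chi\,e^w\langle d\chi,dw\rangle-\int\chi^2e^w\Delta w .
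\]
As $\Delta w$ is bounded on $M^\circ$, it follows that
\begin{equation}\label{E:cacc}
    \int\chi^2e^w|dw|^2\le C\int(\chi^2+|d\chi|^2)\,e^w .
\end{equation}
The same inequality holds when $\chi$ has compact support in $M$. To see this,
multiply $\chi$ by a function of $w$ which vanishes for $w\le-2R$, equals $1$ for
$w\ge-R$, and is affine in between. By local integrability, the extra term tends to
zero as $R\to\infty$.

Since $M$ is complete, we can let $\chi$ increase to $1$ with $|d\chi|\le1$. The
lemma then follows from \eqref{E:cacc} and \eqref{E:mass}.
\end{proof}

\subsection{Complete metrics}
For a small $\eta>0$ put $\tilde w=w-\eta\log(-w)$. On $M^\circ$, multiply the smooth
metric of every $G_j$ by the same function $e^{\tilde w}$. The curvature of the new
metric on $G_j$ is $-\omega_j$, where
\[
    \omega_j=\Theta_K+j\Theta_N+\ddb w+\frac{\eta}{|w|}\,\ddb w
    +\frac{\eta}{w^2}\,i\partial w\wedge\db w .
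\]
By \eqref{E:positive}, if $\eta$ is small enough then $\omega_1,\dots,\omega_r$ are
K\"ahler forms on $M^\circ$, all comparable to the Hermitian form
\[
    \Omega=\omega_Y+\frac{1}{w^2}\,i\partial w\wedge\db w .
\]
This form is complete on $M^\circ$. Indeed $\omega_Y$ is complete on $M$, and the
function $\log(-w)$, which tends to infinity along $M\setminus M^\circ$, has bounded
differential for $\Omega$.

From now on, square integrability on $M^\circ$ refers to $\Omega$ and to the new
metrics on the bundles $G_j$. A form is called bounded if it is bounded for
$\omega_Y$ and the smooth metrics.

\begin{lemma}\label{L:L2}
Let $1\le j\le r$.
\begin{enumerate}
\item Bounded forms on $M^\circ$ with values in $G_j$ are square integrable.
\item A $\db$-closed square integrable form of type $(r-j,j-1)$ with values in $G_j$
is $\db$ of a square integrable form. If $j=1$, it is zero.
\item The exterior product with a bounded $N$-valued $1$-form takes square integrable
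forms with values in $G_j$ to square integrable forms with values in $G_{j-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\Omega\ge\omega_Y$, the pointwise norm of a form for $\Omega$ is at most its
norm for $\omega_Y$. This gives (3), because the weight $e^{\tilde w}$ does not
depend on $j$. As $\Omega-\omega_Y$ has rank at most one and $w\le -1$, we have
\[
    e^{\tilde w}\,\Omega^r\le C\,e^w\,(1+|dw|^2)\,\omega_Y^r .
\]
So (1) follows from \eqref{E:mass} and Lemma \ref{L:gradient}. Assertion (2) is
Theorem \ref{T:nakano} on the complete K\"ahler manifold $(M^\circ,\omega_j)$.
\end{proof}

\subsection{Proof of Theorem \ref{T:line}}
The surjection $\pi^*T\F\to N$ is a nowhere vanishing section $\theta$ of
$\pi^*T^*\F\otimes N$. Put $\mathcal C_j=\bigwedge^{r-j}\pi^*T^*\F\otimes G_j$. The
exterior product with $\theta$ defines an exact sequence of vector bundles on $Y$,
\[
    0\to\mathcal C_r\xrightarrow{\ \theta\ }\mathcal C_{r-1}\to\dots\to
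    \mathcal C_1\xrightarrow{\ \theta\ }\mathcal C_0=\mathcal O_Y\to0 .
\]
We let these holomorphic bundle maps act on the coefficients of $(0,q)$-forms, so
that they commute with $\db$. By exactness we can choose, one after the other, smooth
$(0,j-1)$-forms $a_j$ on $Y$ with values in $\mathcal C_j$ such that
\[
    \theta a_1=1,\qquad \theta a_{j+1}=\db a_j\quad(1\le j<r).
\]
Then $\theta\,\db a_r=0$, and hence $\db a_r=0$.

The differential of $M\to L$ gives bundle maps
${\mathcal C_j}_{|M}\to\Omega_M^{r-j}\otimes G_j$. Let $\alpha_j$ be the image of the
restriction of $a_j$ to $M$, and let $\vartheta\in H^0(M,\Omega^1_M\otimes N)$ be the
image of $\theta$. These forms are bounded, because $Y$ is compact. The form
$\alpha_j$ has type $(r-j,j-1)$, and
\[
    \vartheta\alpha_1=J,\qquad \vartheta\alpha_{j+1}=\db\alpha_j\quad(1\le j<r),
    \qquad\db\alpha_r=0 ,
\]
where $J\in H^0(M,K_M\otimes K^{-1})$ is the Jacobian of $M\to L$. This map is finite
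and surjective, so $J$ does not vanish identically.

We now work on $M^\circ$. Put $\beta_{r+1}=0$. By descending induction on $j$, we
construct square integrable forms $\beta_j$ with values in $G_j$ such that
\[
    \alpha_j-\vartheta\beta_{j+1}=\db\beta_j\qquad(2\le j\le r).
\]
Suppose that $1\le j\le r$ and that $\beta_{j+1}$ has been constructed. The form
$\alpha_j-\vartheta\beta_{j+1}$ is square integrable by items (1) and (3) of Lemma
\ref{L:L2}. It is $\db$-closed: this is clear for $j=r$, and for $j<r$ we have
\[
    \db(\alpha_j-\vartheta\beta_{j+1})=\vartheta(\alpha_{j+1}-\db\beta_{j+1})
    =\vartheta\vartheta\beta_{j+2}=0 .
\]
If $j\ge2$, item (2) of Lemma \ref{L:L2} provides $\beta_j$. If $j=1$, it gives
$\alpha_1=\vartheta\beta_2$. But then $J=\vartheta\vartheta\beta_2=0$ on $M^\circ$, a
contradiction. \qed


\section{Nef quotients}\label{S:proof}

\subsection{Reduction to rank one}
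A nef bundle of rank $k$ supplies, on a finite cover, the $k-1$ directions of
positivity which a divisor may lack.

\begin{lemma}\label{L:multisection}
Let $\E$ be a nef vector bundle of rank $k\ge1$ on $X$, and let $D$ be a divisor with
$\nu(D)>n-k$. Then there are a finite surjective morphism $\pi:Y\to X$ from a
projective manifold and a quotient line bundle $N$ of $\pi^*\E$ such that $\pi^*D+N$
is big.
\end{lemma}
\begin{proof}
Let $\P(\E)$ be the bundle of rank one quotients of $\E$, let $\xi$ be its
tautological class, which is nef, and let $H$ be a very ample divisor on it. We omit
pull-backs from the notation.

Starting from $Y_0=\P(\E)$, we construct smooth connected hypersurfaces
$Y_i\subset Y_{i-1}$, for $1\le i\le k-1$, such that the fibers of $Y_i\to X$ have
pure dimension $k-1-i$. The components of the fibers of $Y_{i-1}\to X$ have positive
dimension, so containing one of them imposes at least $d+1$ conditions on a member of
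$|dH|$. If $d>n$, a general member of $|dH|$ therefore contains no component of any
fiber. By Bertini's theorem we can take for $Y_i$ its intersection with $Y_{i-1}$.
Put $Y=Y_{k-1}$ and $N=\xi_{|Y}$. The morphism $\pi:Y\to X$ is finite, and it is flat
because $X$ and $Y$ are smooth.

Let $A$ be ample on $X$, and choose $\delta>0$ such that $H-\delta(A+\xi)$ is nef.
Put $\nu=\nu(D)$, so that $n-\nu\le k-1$. Given a rational $\varepsilon>0$, let
$\mu:\tilde X\to X$ and $D'$ be as in \S\ref{S:nu}, with
$D'^{\,\nu}\cdot A^{n-\nu}\ge c_0$. The scheme $\tilde Y=Y\times_X\tilde X$ is flat
over $\tilde X$, hence integral and birational to $Y$. It is a complete intersection
of $k-1$ multiples of $H$ in $\P(\mu^*\E)$. All the classes involved being nef, we get
\begin{align*}
    (D'+\xi)^n\cdot\tilde Y
    &\ \ge\ \delta^{k-1}\,D'^{\,\nu}\cdot\xi^{n-\nu}\cdot(A+\xi)^{k-1}\\
    &\ \ge\ \delta^{k-1}\,D'^{\,\nu}\cdot A^{n-\nu}\cdot\xi^{k-1}
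    \ \ge\ \delta^{k-1}c_0 .
\end{align*}
It follows that $\vol_Y(D+\varepsilon A+N)\ge\delta^{k-1}c_0$ for every rational
$\varepsilon>0$. By continuity of the volume, $\pi^*D+N$ is big.
\end{proof}

\subsection{Proof of the main result (Theorem \ref{TI:main} of the Introduction)}
Let $\E$ be a nef quotient bundle of $T\F$ of rank $k$. We may assume $k\ge1$.
Suppose that $\nu(\KF)>n-k$; in particular $\KF$ is pseudo-effective. Apply Lemma
\ref{L:multisection} with $D=\KF$. The line bundle $N$ is a quotient of $\pi^*\E$, so
it is nef and it is a quotient of $\pi^*T\F$. Since $\pi^*\KF\otimes N$ is big, this
contradicts Theorem \ref{T:line}. \qed

\medskip

Corollary \ref{CI:zeros} follows at once. In (1), a nowhere vanishing section would
be a surjection $T\F\to N$. In (2), the differential of $f$ is a surjection
$T\F\to f^*TZ$.

\begin{remark}\label{R:sharp}
Theorem \ref{TI:main} is sharp for every $k$. Let $Z$ be a smooth ample hypersurface
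in an abelian variety of even dimension at least four, endowed with a holomorphic
symplectic form. The kernel of the restriction of this form to $Z$ is a regular
foliation by curves $\mathcal G$, and $K_{\mathcal G}=\mathcal O_Z(Z)$ is ample. Its
general leaf is not algebraic, by Hwang and Viehweg \cite{HV}. Products of such
foliations are regular foliations of general type of any dimension. Take the product
of one of them, on a manifold $Z'$, with the one-leaf foliation of an abelian variety
$T$ of dimension $k$. We obtain a foliation $\F$ on $X=Z'\times T$ such that $T\F$
has a trivial quotient of rank $k$ and $\kappa(\KF)=\dim X-k$.
\end{remark}


\end{document}
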